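\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb}
\newcommand{\mcl}{\mathcal}
\newcommand{\frk}{\mathfrak}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\cc}{\mathbf c}
\newcommand{\uh}{\underline h}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ar}{\operatorname{Around}}
\newcommand{\Ac}{\operatorname{Across}}
\newcommand{\Cr}{\operatorname{Cross}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{The distance exponent of Liouville quantum gravity\\ near matter central charge $25$}
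\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Liouville quantum gravity (LQG) metric is constructed from a parameter $\xi>0$. Its matter central charge is $\cc=25-6Q(\xi)^2$, where $Q$ is the non-explicit distance exponent of Liouville first passage percolation. For large $\xi$, the known bounds place $Q(\xi)$ between $e^{-C\xi}$ and $C/\xi$. We prove that $Q(\xi)$ is comparable to $\xi^{-2}$, up to universal constants. Thus $\xi$ diverges like $(25-\cc)^{-1/4}$ as $\cc\to25$. For the upper bound, we build short paths by iterating level lines of the Gaussian free field. For the lower bound, we show that the length of an optimal path is spread out with entropy at least of order $1/\xi$ per scale.
\end{abstract}

\tableofcontents

\section{Introduction}

Liouville quantum gravity (LQG) is a family of random geometries in two dimensions, indexed by a \emph{matter central charge} $\cc$. It carries a metric throughout the range $\cc<25$. This includes the supercritical phase $\cc\in(1,25)$, where the coupling constant is complex. The metric is not defined directly in terms of $\cc$, but through the following approximation.

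\begin{defn}
Let $h$ be a whole-plane Gaussian free field (GFF) with mean zero on the unit circle. Let $h^*_\ep$ be its convolution with the heat kernel at time $\ep^2/2$. For $\xi>0$, the \emph{$\ep$-Liouville first passage percolation (LFPP)} length of a path $P$ is $\int_P e^{\xi h_\ep^*(z)}|dz|$. We write $\frk a_\ep$ for the median of the least length of a left-right crossing of $[0,1]^2$.
\end{defn}

By~\cite[Proposition 1.1]{DG23a}, there is a continuous nonincreasing function $Q:(0,\infty)\to(0,\infty)$ such that
\begin{equation}\label{eqn-Q}
\frk a_\ep=\ep^{1-\xi Q(\xi)+o(1)}\qquad\text{as }\ep\to0 .
\end{equation}
The central charge associated with $\xi$ is $\cc=25-6Q(\xi)^2$. For $\cc<1$, the rescaled LFPP metrics converge to the LQG metric $D_h$ by~\cite{DDDF20,GM21}. Convergence for all $\xi>0$ took three further steps: tightness~\cite{DG23a}, Pfeffer's axiomatic description of the subsequential limits~\cite{Pfe21}, and uniqueness~\cite{DG23b}.

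This theory does not say which $\xi$ belongs to a given $\cc$. Its H\"older exponents, its KPZ formula and its description of singular points all involve the unknown function $Q$. For $\cc<1$, finding $Q$ amounts to finding the Hausdorff dimension of LQG, one of the main open problems in the subject~\cite{DDG21}. Earlier results fall into three groups.
\begin{itemize}
\item \emph{Moderate $\xi$.} The only known value is $Q(1/\sqrt6)=5/\sqrt6$. Bounds at other values are given in~\cite{DG20,GP19,CC26}.
\item \emph{Small $\xi$, or $\cc\to-\infty$.} Here $\xi Q(\xi)\to1$. Ding and Goswami~\cite{DGo19} proved that $1-\xi Q(\xi)\ge \xi^{4/3+o(1)}$.
\item \emph{Large $\xi$, or $\cc\to25$.} Gwynne and Pfeffer~\cite{GP19} showed that $0\le Q(\xi)=O(1/\xi)$, and asked whether $Q$ reaches zero at a finite $\xi$. Ding, Gwynne and Sep\'ulveda~\cite{DGS21} showed that it does not: $Q(\xi)\ge c_0\xi^{-1}e^{-c_1\xi}$.
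\end{itemize}
In the last regime even the leading order was unknown. To our knowledge, it was open whether $Q$ decays polynomially, and whether $\xi Q(\xi)\to0$.

\subsection{The relation between \texorpdfstring{$\xi$ and $\cc$ as $\cc\to25$}{xi and c near 25}}

Our main result determines the order of $Q$.

\begin{thm}\label{thm-main}
There is a universal constant $C$ such that
\[
C^{-1}\xi^{-2}\le Q(\xi)\le C\xi^{-2}\qquad\text{for all }\xi\ge1 .
\]
Equivalently, for $\xi\geq1$ the parameter $\xi$ is comparable to $(25-\cc)^{-1/4}$.
\end{thm}

In particular, the LFPP exponent $1-\xi Q(\xi)$ in~\eqref{eqn-Q} tends to $1$, at rate $1/\xi$. The theorem also locates the transition in the KPZ formula of~\cite[Theorem 1.15]{Pfe21}. For a deterministic Borel set whose Hausdorff and packing dimensions agree, the $D_h$-dimension becomes infinite when the Euclidean dimension passes a threshold of order $\xi^{-4}$.

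We obtain the lower bound from an estimate on the increments of $Q$.

\begin{thm}\label{thm-increment}
There are universal constants $\xi_0,c>0$ such that
\[
Q(\xi_1)-Q(\xi_2)\ge c\,(\xi_1^{-2}-\xi_2^{-2})\qquad\text{whenever }\xi_0\le\xi_1\le\xi_2 .
\]
\end{thm}

We do not prove that $\xi^2Q(\xi)$ has a limit.

\subsection{The methods, and their relation to earlier work}

When $\xi$ is large, the length of a path comes from the few places where the field along it is highest. Two such places contribute comparably only if their heights agree to within about $1/\xi$. Both halves of our proof make precise the idea that this happens with probability of order $1/\xi$ per scale, so that $\xi Q(\xi)$ has order $1/\xi$.

Section~\ref{sec-upper} proves the upper bound, using the level lines of Schramm and Sheffield~\cite{SS13}. Iterating level lines is a familiar way to explore the GFF~\cite{WW17,ASW19}, and level sets were used to bound $Q$ from below in~\cite{DGS21}. Our iteration alternates the orientation of the lines and lowers the boundary values by order $1/\xi$ at each step.

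Sections~\ref{sec-compare} and~\ref{sec-entropy} prove the lower bound. The derivative of $\xi^{-1}\log(\text{distance})$ in $\xi$ is $-\xi^{-2}$ times an entropy. This is an infinitesimal form of the comparison between different values of $\xi$ used in~\cite{GP19}. We bound the entropy by adding bump functions to the field, a technique central to~\cite{GM21,DG23b}.

For this we need to compare distances around and across annuli uniformly in $\xi$. The lack of such a comparison is also an obstacle in Kavvadias' work on varying $\xi$~\cite{Kav25}. We prove one, at most scales, for a variant of LFPP with the same exponent. The proof combines our upper bound with the idea, due to Dub\'edat and Falconet~\cite{DF20}, of deriving Russo--Seymour--Welsh estimates from conformal maps.

\subsection{Basic notation and results that we use}\label{sec-notation}

We write $B_r(z)$ and $B_r(K)$ for open Euclidean neighborhoods, and $\BB A_{r_1,r_2}(z)=\{w: r_1<|w-z|<r_2\}$. A square $S$ has center $v_S$ and side length $|S|$. The circle average of $h$ on $\partial B_r(z)$ is $h_r(z)$. Constants $c,C$ may change from line to line, and are universal unless we say otherwise.

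\medskip\noindent
\textbf{The field.} Our fields have covariance $-\log|z-w|+O(1)$ near the diagonal, and $(f,g)_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla g$. Modulo constants, the whole-plane GFF is invariant under translations and scalings. On a bounded open set it is the sum of a zero-boundary GFF and a harmonic function. The first is independent of the second viewed modulo constants, and the zero-boundary parts on disjoint sets are independent. If $f$ is smooth with compact support and $\Psi\ge0$ is a function of $h$ modulo constants, the Cameron--Martin formula gives
\begin{equation}\label{eqn-cm}
\BB E[\Psi(h)]=\BB E\big[\Psi(h+f)\,e^{-(h,f)_\nabla-(f,f)_\nabla/2}\big].
\end{equation}

The next lemma is~\cite[Lemma 3.1]{GM20}, applied separately to the residue classes of $J$ modulo $9$.

\begin{lem}\label{lem-annuli}
For each $A>0$ there are $p,C>0$ with the following property. Let $h$ be a whole-plane GFF, let $z\in\BB C$, and let $J\subset\BB Z$ be finite. For $j\in J$, let $E_j$ be an event of probability at least $1-p$ which is determined by $h|_{\BB A_{2^{j-4},2^{j+4}}(z)}$ modulo constants. Then at least half of the events $E_j$ occur, with probability at least $1-Ce^{-A|J|}$.
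\end{lem}

\noindent
\textbf{The metric.} We use the following facts for each fixed $\xi$.
\begin{enumerate}[(M1)]
\item $D_h$ is a length metric, and lengths of paths in an open set are determined by the field in that set. Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$. For the whole-plane GFF, the law of $r^{-\xi Q}e^{-\xi h_r(z)}D_h(z+r\cdot,z+r\cdot)$ does not depend on $z$ or $r$~\cite{DG23b}.
\item For the normalized whole-plane GFF, the $D_h$-distance around a fixed annulus has all positive moments. A.s.\ the Euclidean metric is locally H\"older continuous with respect to $D_h$~\cite[Propositions 1.8 and 1.10]{Pfe21}.
\item The $\ep$-LFPP distance around a fixed annulus, divided by $\frk a_\ep$, is tight as $\ep\to0$~\cite[Proposition 4.1]{DG23a}.
\end{enumerate}
For a GFF on a domain, lengths are defined as usual by local absolute continuity~\cite[Remark 1.5]{GM21}.

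\section{Level lines give the upper bound}\label{sec-upper}

\subsection{Outline of the proof}

Throughout this section we fix $a\in(0,1/400]$ and set
\begin{equation}\label{eqn-params}
\delta=\pi a/2,\qquad s=3a,\qquad\text{so that}\quad s-36s^2>2a .
\end{equation}
Universal constants do not depend on $a$. Let $\mcl S=\{0<\im z<\pi\}$.

We recall the level line coupling; see~\cite{SS13}, \cite[Theorems 1.1.1--1.1.3]{WW17} and~\cite{MS16}. Let $\rho^L,\rho^R>-2$, and consider a GFF on the upper half-plane with boundary values $-\frac\pi2(1+\rho^L)$ on $\BB R_-$ and $\frac\pi2(1+\rho^R)$ on $\BB R_+$. It determines a simple curve from $0$ to $\infty$, which is an SLE$_4(\rho^L;\rho^R)$ with force points $0^-,0^+$. Given the curve, the fields in the complementary components are independent GFFs. Their boundary values are $-\pi/2$ on the left of the curve, $\pi/2$ on its right, and unchanged on $\BB R$. If $\rho^R<0$, the curve hits $\BB R_+$ at arbitrarily small and arbitrarily large points.

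Now let $h$ be a GFF on $\mcl S$ with boundary values $t$ on $\BB R+i\pi$ and $t-\delta$ on $\BB R$. Apply the coupling to $t-2\delta+\pi/2-h$, in the coordinate $e^z$. We get a curve $\eta$ from $-\infty$ to $+\infty$ such that
\[
e^\eta\text{ is an SLE}_4(-2+2a;-a).
\]
Its law, up to parametrization, is invariant under horizontal translations. Each component of $\BB R\setminus\eta$, together with the arc of $\eta$ between its endpoints, bounds a Jordan domain. We call this domain a \emph{pocket}, the interval its \emph{base}, and the arc its \emph{roof}. Given $\eta$, the field in a pocket has boundary values $t-\delta$ on the base and $t-2\delta$ on the roof. So a pocket is a reflected copy of the strip, lowered by $\delta$.

\begin{defn}
A \emph{bead} is a domain $\Omega\subset B_1(0)$ with a conformal or anticonformal bijection $\phi:\mcl S\to\Omega$, considered up to horizontal translations of $\mcl S$. A \emph{field of level $t$} on $\Omega$ is a GFF $h$ such that $h\circ\phi$ has boundary values $t$ on $\BB R+i\pi$ and $t-\delta$ on $\BB R$.

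For each pocket $O$ of $h\circ\phi$, let $\phi_O:\mcl S\to O$ be an anticonformal map taking $\BB R+i\pi$ to the base and $\BB R$ to the roof. The beads $(\phi(O),\phi\circ\phi_O)$ are the \emph{children} of $\Omega$. Given the children, $h$ restricts to a field of level $t-\delta$ on each of them.
\end{defn}

We attach two quantities to a bead, a geometric weight and a crossing distance:
\[
\mcl W(\Omega)=\int_{\BB R}|\phi'(x+i\pi/2)|^s\,dx,\qquad
T(\Omega)=\sup_{x>0}\ \inf_P\ \operatorname{len}(P;D_h).
\]
The infimum is over paths in $\Omega$ from $\phi(\{\re z=-x\})$ to $\phi(\{\re z=x\})$. The upper bound follows from the next two propositions, in which $\Omega$ is deterministic and $\Omega'$ ranges over its children.

\begin{prop}\label{prop-weight}
There is a universal $C_0\geq1$ such that $\BB E\sum_{\Omega'}\mcl W(\Omega')\le C_0\mcl W(\Omega)$.
\end{prop}

\begin{prop}\label{prop-crossing}
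Suppose that $\xi Q(\xi)>s$ and $\mcl W(\Omega)<\infty$. Let $h$ be a field of level $t$ on $\Omega$.
\begin{enumerate}[(a)]
\item $\BB E\,T(\Omega)\le C_\xi e^{\xi t}\mcl W(\Omega)$, where $C_\xi$ depends only on $\xi$.
\item Almost surely, $T(\Omega)\le\sum_{\Omega'}T(\Omega')$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-main}, upper bound]
Define $A$ by $C_0e^{-\pi A/2}=1/2$. Since $Q$ is nonincreasing, it suffices to treat $\xi\ge400A$. Take $a=A/\xi$. We show that $\xi Q(\xi)\le s=3A/\xi$.

Suppose not. Start from a field of level $0$ on the unit disk $\Omega_0$, which has finite weight. Let $\mcl G_n$ be the $n$th generation of its descendants. Apply the two propositions conditionally on each generation. For $n\ge2$ this gives
\[
\BB E\sum_{\Omega\in\mcl G_2}T(\Omega)\le\BB E\sum_{\Omega\in\mcl G_n}T(\Omega)
\le C_\xi e^{-\xi\delta n}C_0^n\mcl W(\Omega_0)=C_\xi2^{-n}\mcl W(\Omega_0).
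\]
So a.s.\ $T(\Omega)=0$ for every $\Omega\in\mcl G_2$.

The two ends of a bead in $\mcl G_2$ are distinct points on the roof of a first-generation pocket. Such ends accumulate at the endpoints of that roof, and near its endpoints the roof lies in the open disk. Hence some $\Omega\in\mcl G_2$ has an end in the open disk. For large $x$, every path in the definition of $T(\Omega)$ crosses a fixed small annulus around this end. By (M2), $T(\Omega)>0$, a contradiction.
\end{proof}

\subsection{A boundary estimate which is uniform in \texorpdfstring{$a$}{a}}

For $x\in\BB R$, let $d(x)$ be the distance from $x$ to the roof of the pocket whose base contains $x$. Set $d(x)=0$ if $x\in\eta$. The law of $d(x)$ does not depend on $x$.

\begin{lem}\label{lem-boundary}
$\BB E[d(0)^{-(1-2a)}]\le C$. In particular, $\eta\cap\BB R$ a.s.\ has Lebesgue measure zero.
\end{lem}

\begin{proof}
Let $g_t$ be the Loewner maps of $\gamma=e^\eta$, with driving function $W$ and force points $V^L\le W\le V^R$. Thus
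\[
dW=2\,dB+\Big(\frac{-2+2a}{W-V^L}-\frac a{W-V^R}\Big)dt,\qquad dV^{L}=\frac{2\,dt}{V^{L}-W},\qquad dV^{R}=\frac{2\,dt}{V^{R}-W},
\]
and the drift integrals converge absolutely~\cite[Section 2.2]{MS16}. Let $\tau$ be the first time that $\gamma$ hits $[1,\infty)$. For $t<\tau$, let $L\le U\le R$ be the values of $g_t'(1)/(g_t(1)-v)$ at $v=V^L,W,V^R$. They are positive and start from $1$. The Koebe quarter theorem, applied to the Schwarz reflection of $g_t^{-1}$, gives
\begin{equation}\label{eqn-koebe}
\dist(1,\gamma[0,t])\ge 1/(4R_t).
\end{equation}

Put $d\sigma=g_t'(1)^2(g_t(1)-W)^{-4}dt$. It\^o's formula gives $dU=g_t'(1)(g_t(1)-W)^{-2}dW$, and
\[
dR=\Big(\frac2{R-U}+\frac2U\Big)d\sigma,\qquad
dL=\Big(\frac2{L-U}+\frac2U\Big)d\sigma,\qquad
dU=dM+(1-a)\,dL+\frac a2\,dR .
\]
Here $M$ is a local martingale with $d\langle M\rangle=4\,d\sigma$. Define
\[
Y=U-(1-a)L,\qquad Z=R-(1-a)L .
\]
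Then $0<Y\le U$, $Y\le Z\le R$, $Y_0=Z_0=a$, and $dY=dM+\frac a2dR$. Since $Y=aU+(1-a)(U-L)$, convexity of $1/x$ gives
\[
dZ=\Big(\frac2{R-U}+\frac{2a}U+\frac{2(1-a)}{U-L}\Big)d\sigma\ \ge\ \Big(\frac2{R-U}+\frac2Y\Big)d\sigma=\frac{2Z\,d\sigma}{Y(R-U)} .
\]
With $p=1-a/2$, the drift of $Y^p$ is therefore
\[
pa\,Y^p\Big(\frac1{Y(R-U)}+\frac1{YU}-\frac1{Y^2}\Big)d\sigma\ \le\ \frac a2\,Y^p\,\frac{dZ}Z .
\]
So $G=Y^pZ^{-3a/2}$ has drift at most $-aG\,dZ/Z$. Along localizing stopping times $\theta\uparrow\tau$,
\begin{equation}\label{eqn-super}
\BB E[G_\theta]+a\,\BB E\int_0^\theta G\,\frac{dZ}Z\le G_0=a^{1-2a}.
\end{equation}
The process $H=YZ^{-2a}$ satisfies $0\le H\le G$ and has drift $\frac a2Z^{-2a}dR-2aH\,dZ/Z$. By~\eqref{eqn-super},
\[
\frac a2\,\BB E\int_0^\theta Z^{-2a}\,dR\le\BB E[H_\theta]+2a\,\BB E\int_0^\theta H\,\frac{dZ}Z\le2a^{1-2a}.
\]
As $Z\le R$, we get $\BB E[R_\theta^{1-2a}]\le1+4a^{-2a}\le10$. By~\eqref{eqn-koebe} and monotone convergence,
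\[
\BB E[\dist(1,\gamma[0,\tau])^{-(1-2a)}]\le40 .
\]
The exponential map takes the roof above $0$ into $\gamma[0,\tau]$. So $\dist(1,\gamma[0,\tau])\le2d(0)$ whenever $d(0)\le1$, and the lemma follows.
\end{proof}

\subsection{Bounding the weight of the children}

Beads have fractal boundaries, and we have no control on their shape. The next lemma shows that this costs only $O(s^2)$ in the exponent.

\begin{lem}\label{lem-means}
Fix $y_0<\pi$. There is a constant $C=C(y_0)$ such that for every bead and every $y\in(0,y_0]$,
\[
\int_{\BB R}|\phi'(x+iy)|^s\,dx\le Cy^{-36s^2}\mcl W(\Omega).
\]
\end{lem}

\begin{proof}
If $f$ is univalent in the unit disk, then $g=\log (f'/f'(0))$ has Bloch norm at most $6$. Makarov's inequality~\cite[Theorem 8.9]{Pom92} says that the mean of $|g|^{2n}$ on the circle of radius $r$ is at most $n!\,\big(36\log\frac1{1-r^2}\big)^n$. Since $e^{s|g|}\le2\cosh(s|g|)$ and $(2n)!\ge(n!)^2$, the mean of $|f'|^s$ on that circle is at most $2|f'(0)|^s(1-r^2)^{-36s^2}$.

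We may assume that $\phi$ is conformal. By Koebe distortion we may also assume that $y\le1/2$. Let $\Theta(w)=i\pi/2+\log\frac{1+w}{1-w}$, which maps the disk onto $\mcl S$. For $x\in[0,1]$, the points $\Theta^{-1}(x+iy)$ and $(1-y)\Theta^{-1}(x)$ are at bounded hyperbolic distance. Taking $f=\phi(k+\Theta)$ and using Koebe distortion, we obtain
\[
\int_k^{k+1}|\phi'(x+iy)|^sdx\le Cy^{-36s^2}|\phi'(k+i\pi/2)|^s\le Cy^{-36s^2}\int_k^{k+1}|\phi'(x+i\pi/2)|^sdx .
\]
Now sum over $k\in\BB Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-weight}]
Let $\mcl N$ be the union over pockets $O$ of the sets $\phi_O(\{\pi/4\le\im w\le3\pi/4\})$. Suppose that $z=x+iy\in\mcl N\cap O$. Seen from $z$, the base and the roof of $O$ each have harmonic measure at least $1/4$. This has three consequences, for a large universal constant $A_1$.
\begin{itemize}
\item By the Beurling estimate, $cy\le\dist(z,\partial O)\le\min\{y,\pi-y\}$. In particular, $y\le y_0$ for a universal $y_0<\pi$.
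\item The roof comes within distance $A_1y$ of $z$. Indeed, Brownian motion from $z$ travels that far before hitting $\BB R$ with probability $O(1/A_1)$.
\item The base meets $[x-A_1y,x+A_1y]$ in a set of length at least $cy$. Indeed, the Poisson kernel of the half-plane is at most $1/y$ and has mass $O(1/A_1)$ outside this interval.
\end{itemize}
By the last two points, $d\le2A_1y$ on a subset of $[x-A_1y,x+A_1y]$ of length at least $cy$. Taking expectations gives
\begin{equation}\label{eqn-N}
\BB P[x+iy\in\mcl N]\le C\,\BB P[d(0)\le2A_1y].
\end{equation}

By Koebe distortion, the weight of the child $\phi(O)$ is comparable to the area integral of $|(\phi\circ\phi_O)'|^s$ over $\{\pi/4\le\im w\le3\pi/4\}$. There $|\phi_O'(w)|$ is comparable to $\dist(\phi_O(w),\partial O)$, and so to $\im\phi_O(w)$ by the first point. Changing variables,
\[
\sum_{\Omega'}\mcl W(\Omega')\le C\int_{\mcl N}|\phi'(x+iy)|^s\,y^{s-2}\,dx\,dy .
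\]
By~\eqref{eqn-N}, Lemma~\ref{lem-means} and~\eqref{eqn-params}, the expectation of the right side is at most
\[
C\,\mcl W(\Omega)\int_0^{y_0}\BB P[d(0)\le2A_1y]\,y^{2a-2}\,dy\le C\,\mcl W(\Omega)\,\BB E[d(0)^{-(1-2a)}].
\]
Lemma~\ref{lem-boundary} completes the proof.
\end{proof}

\subsection{Crossing a bead}

A \emph{Whitney square} of $\Omega$ is a maximal dyadic square $S\subset\Omega$ with $\dist(S,\partial\Omega)\ge10|S|$. Let $\omega(S)$ be the $D_h$-distance around $\BB A_{|S|,2|S|}(v_S)$.

\begin{lem}\label{lem-whitney}
For a field of level $t$, every Whitney square and every $k\geq1$ satisfy $\BB E[\omega(S)^k]\le C_{\xi,k}\,e^{k\xi t}|S|^{k\xi Q}$.
\end{lem}

\begin{proof}
The mean of the field is at most $t$, so by (M1) it suffices to treat a zero-boundary GFF $h^0$. Let $r=|S|$. Write $\hat h=h^0+\frk h$ on $\Omega$, where $\hat h$ is a whole-plane GFF with $\hat h_r(v_S)=0$ and $\frk h$ is harmonic. By (M1) and (M2), the estimate holds for $\hat h$. By the Cauchy--Schwarz inequality, it remains to bound the exponential moments of $\sup_{B_{2r}(v_S)}|\frk h|$, uniformly in $\Omega$ and $S$.

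The variable $\frk h(v_S)=-h^0_r(v_S)$ is Gaussian with bounded variance, because the conformal radius of $\Omega$ at $v_S$ is comparable to $r$. The difference $\frk h(z)-\frk h(v_S)$ is the conditional expectation of $\hat h_r(z)-\hat h_r(v_S)$ given $\frk h$ modulo constants. Jensen's inequality and scale invariance bound the exponential moments of its supremum.
\end{proof}

We need two deterministic observations. First, let $\gamma\subset\{0<\im z\le\pi/2\}$ be a piecewise smooth curve of infinite hyperbolic length in $\mcl S$. Then
\begin{equation}\label{eqn-count}
\sum_{S:\,S\cap\phi(\gamma)\ne\emptyset}|S|^s\le C\int_\gamma|\phi'(z)|^s(\im z)^{s-1}|dz| ,
\end{equation}
where the sum is over Whitney squares. Indeed, $\dist(\phi(z),\partial\Omega)$ is comparable to $|\phi'(z)|\im z$. Each square in the sum meets an arc of $\phi(\gamma)$ of hyperbolic length one, and these arcs have bounded overlap.

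Second, let $K\subset\Omega$ be a connected compact set which meets both crosscuts $\phi(\{\re z=\pm x\})$. Suppose that $K$ is covered by finitely many paths $P_i\subset K$ and Whitney squares $S_j$ meeting $K$. Then
\begin{equation}\label{eqn-glue}
\text{the $D_h$-distance in $\Omega$ between the crosscuts is at most }\sum_i\operatorname{len}(P_i;D_h)+\sum_j\omega(S_j).
\end{equation}
To see this, take a nearly optimal loop around each $S_j$. The paths and the filled-in loops form a connected compact subset of $\Omega$. Its outer boundary is connected, meets both crosscuts, and lies in the union of the paths and loops.

\begin{proof}[Proof of Proposition~\ref{prop-crossing}]
For (a), apply~\eqref{eqn-glue} to segments of $\phi(\BB R+i\pi/2)$. Then use Lemma~\ref{lem-whitney}, the inequality $|S|^{\xi Q}\le|S|^s$, and~\eqref{eqn-count}.

For (b), we must join crossings of the children across the Cantor set $\eta\cap\BB R$. Choose $k\geq1$ with $k(\xi Q-s)\ge2$. By Lemma~\ref{lem-whitney}, $\sum_S(\omega(S)/|S|^s)^k$ has finite mean. So $\Xi=\sup_S\omega(S)/|S|^s$ is a.s.\ finite.

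Fix $y\in(0,1)$. Let $t_j=t_0+jy$ for $j\in\BB Z$, where $t_0$ is uniform in $[0,y]$ and independent of $h$. Almost surely no $t_j$ lies on $\eta$. Call $j$ \emph{hit} if $\eta$ meets $[t_j,t_{j+1}]$. Let $\Pi_j$ be the part in $\mcl S$ of the boundary of the square $[t_j,t_{j+1}]\times[0,y]$, and set
\[
\mcl E_y=\sum_{j\text{ hit}}\int_{\Pi_j}|\phi'(z)|^s(\im z)^{s-1}|dz| .
\]
Given $t_0$, each $j$ is hit with probability at most $\BB P[d(0)\le y]\le Cy^{1-2a}$. Average over $t_0$, and apply Lemma~\ref{lem-means} to the horizontal and vertical sides. This gives
\[
\BB E[\mcl E_y]\le Cy^{1-2a}\,\mcl W(\Omega)\Big(y^{s-36s^2-1}+\frac1y\int_0^yv^{s-36s^2-1}dv\Big),
\]
which tends to $0$ as $y\to0$, by~\eqref{eqn-params}.

Fix $x>0$. List from left to right the pockets $O_1,\dots,O_m$ whose bases contain a point $t_j\in[-x-y,x+y]$. We may assume that each $T(\phi(O_i))$ is finite. Since $O_i$ is a Jordan domain, it contains a path $P_i$ whose ends are as close as we like to the two endpoints of its base, and whose image has $D_h$-length at most $T(\phi(O_i))+y/m$.

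For $i<m$, there is a hit index $j$ with $t_j$ in the base of $O_i$ and $t_{j+1}$ in the base of $O_{i+1}$. Each of $P_i$ and $P_{i+1}$ has one end under $\Pi_j$ and the other end outside, so both meet $\Pi_j$. Hence the paths $P_i$, together with compact arcs of these curves $\Pi_j$, form a connected set meeting both lines $\re z=\pm x$. By~\eqref{eqn-glue} and~\eqref{eqn-count}, and since $x$ was arbitrary,
\[
T(\Omega)\le\sum_{\Omega'}T(\Omega')+y+C\,\Xi\,\mcl E_y .
\]
Let $y\to0$.
\end{proof}

\section{Comparing distances around and across annuli}\label{sec-compare}

From now on $\xi\ge1$ and $h$ is a whole-plane GFF. We regularize the field at scale $1$ and study distances at large scales.

\subsection{A variant of LFPP, and outline of the proof}

A conformal map distorts a mollifier. The resulting errors are too large for us once they are exponentiated with a large $\xi$. We therefore use all mollifiers at once.

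\begin{defn}
A \emph{cell} is a closed unit square with vertices in $\BB Z^2$. For a smooth function $\psi$, let $\|\psi\|$ be the maximum of $1$ and the sup norms of its partial derivatives of order $0$, $1$ and $2$. For a cell $S$, set
\[
\uh(S)=\inf_\psi\big\{(h,\psi)+3\log\|\psi\|\big\},
\]
where $\psi$ ranges over smooth probability densities supported in $B_2(v_S)$. The \emph{cost} $\mathsf L_h(K)$ of a compact set $K$ is the least value of $\sum_{S\in\mcl P}e^{\xi\uh(S)}$ over collections $\mcl P$ of cells which cover $K$.
\end{defn}

The infimum can be taken over a countable set, and it is a.s.\ finite. Indeed, let $\sigma_r$ be the uniform probability measure on the circle of radius $r=1/\|\psi\|$. Then $(h,\psi)=\int\psi h_r+(h,\psi-\psi*\sigma_r)$. The first term is at least $3\log r$ minus a random constant, by the standard bound on circle averages~\cite{HMP10}. The second is bounded, because $\psi-\psi*\sigma_r$ is bounded in $C^1$ and $h\in H^{-1}_{\rm loc}$. From the definition, a smooth function $f$ satisfies
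\begin{equation}\label{eqn-weyl}
|\underline{h+f}(S)-\uh(S)-f(v_S)|\le2\sup|\nabla f| .
\end{equation}

Let $A_n(z)=\BB A_{2^n,2^{n+1}}(z)$ for $z\in\BB Z^2$, and let $\Sigma_N=[0,2^N]^2$. We consider three quantities.
\begin{itemize}
\item $\Ac_n(z)$ is the least cost of a path in $\overline{A_n(z)}$ between the two boundary circles.
\item $\Ar_n(z)$ is the least cost of a compact subset of $A_n(z)$ which separates the two boundary circles.
\item $\Cr_N$ is the least cost of a left-right crossing of $\Sigma_N$.
\end{itemize}
Each is a minimum of finitely many sums over cells. By planar duality, a finite union of cells which meets every top-bottom crossing of $\Sigma_N$ contains a left-right crossing. So
\begin{equation}\label{eqn-dual}
\Cr_N\le\mathsf L_h(K)\quad\text{whenever $K$ meets every top-bottom crossing of $\Sigma_N$.}
\end{equation}
This section proves the following two propositions.

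\begin{prop}\label{prop-exponent}
Normalize $h$ so that $h_{2^N}(0)=0$. For fixed $\xi$, we have $\log\Cr_N/(\xi N\log2)\to Q(\xi)$ in probability as $N\to\infty$.
\end{prop}

\begin{prop}\label{prop-compare}
For each $p\in(0,1/2)$ there are constants $M$ and $\xi_0$ with the following property. For every $\xi\ge\xi_0$,
\begin{equation}\label{eqn-compare}
\BB P\big[\Ar_n(0)\le e^{M\xi}\Ac_n(0)\big]\ge1-2p
\end{equation}
for all $n\in\BB N$ outside a set of upper density at most $1/10$.
\end{prop}

The point of Proposition~\ref{prop-compare} is that $M$ does not depend on $\xi$. We first use a conformal map to show that separating sets about as cheap as crossings exist with a small positive probability. We then raise this probability. By the upper bound in Theorem~\ref{thm-main}, there is a loop on which the coarse field is very negative except at a few places. They are so few that a small probability at each scale is enough to bypass all of them.

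\subsection{Conformal maps and the distance exponent}

\begin{lem}\label{lem-map}
Let $K$ be compact, and let $F$ be an injective holomorphic map on $B_3(K)$ with $|F'|\le1/4$. Suppose that pushing forward by $F$ multiplies $\|\psi\|$ by at most $\Lambda$, for densities $\psi$ supported in $B_3(K)$. If $\wt h\circ F-h$ is a continuous function bounded above by $\kappa$ on $B_3(K)$, then
\[
\mathsf L_{\wt h}(F(K))\le4(\Lambda^3e^\kappa)^\xi\,\mathsf L_h(K).
\]
For $F(z)=2^{-j}z$ with $j\ge2$, we can take $\Lambda=2^{4j}$.
\end{lem}

\begin{proof}
Let $S$ be a cell meeting $K$. Then $F(S)$ meets at most four cells $S'$. The set $F(B_2(v_S))$ has diameter at most $1$, so it lies in $B_2(v_{S'})$ for each of them. Pushing forward test functions gives $\underline{\wt h}(S')\le\uh(S)+\kappa+3\log\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-exponent}]
Let $D_N$ be the least value of $\int_Pe^{\xi h_1^*}|dz|$ over left-right crossings of $\Sigma_N$. By scaling and~\eqref{eqn-Q}, its median is $2^{N(\xi Q+o(1))}$. Moreover, $\log D_N$ is a $\xi$-Lipschitz function, in the sup norm, of a Gaussian field with variance $O(N)$. By Gaussian concentration, $\log D_N/(\xi N\log2)\to Q$ in probability. It remains to compare $D_N$ with $\Cr_N$. The estimates below hold with probability tending to $1$.

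Use the translates of one fixed test function. A Gaussian union bound gives $\uh(S)\le\inf_{B_2(v_S)}h_1^*+C\sqrt N$ for all cells meeting $\Sigma_N$. A crossing which meets $S$ has Euclidean length at least $1$ in $B_2(v_S)$. Hence $\Cr_N\le Ce^{C\xi\sqrt N}D_N$.

For the converse, fix $\zeta\in(0,1/2)$ and let $m=\lceil\zeta N\rceil$. For $z\in\BB Z^2$, let $E_j(z)$ be the event that $\uh(S)\ge h_{2^j}(z)-9j$ for all cells $S$ meeting $\partial B_{2^j}(z)$. Put $\wt h=h(z+2^{j+1}\cdot)$. For large $j$, rescaling test functions shows that these cells satisfy
\[
\uh(S)\ge\underline{\wt h}([0,1]^2)-12(j+1)\log2 .
\]
The law of $\underline{\wt h}([0,1]^2)-h_{2^j}(z)$ does not depend on $j$, and $12\log2<9$. So $\BB P[E_j(z)]\to1$ as $j\to\infty$. By Lemma~\ref{lem-annuli} and a union bound, every $z\in\BB Z^2\cap\Sigma_N$ has some $j\in[m/2,m]$ for which $E_j(z)$ occurs. A Gaussian union bound, with variances $O(m)$, also gives
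\[
\sup_{B_{2^{m+1}}(z)}h_1^*\le h_{2^j}(z)+C\sqrt\zeta N\qquad\text{for all $z\in\BB Z^2\cap\Sigma_N$ and $j\in[m/2,m]$.}
\]

Take an optimal crossing $P$ and an optimal cover of it. Divide $\Sigma_N$ into squares of side $2^m$. For each such square $\Sigma'$ meeting $P$, choose $z\in\BB Z^2\cap\Sigma'$ within distance $1$ of $P$. Since $P$ meets $\partial B_{2^j}(z)$, the cover has a cell $S$ within distance $2^m$ of $\Sigma'$ with $\uh(S)\ge\sup_{\Sigma'}h_1^*-C\sqrt\zeta N$. Each cell is used a bounded number of times. The squares $\Sigma'$ contain a polygonal crossing with length at most $2^{m+1}$ in each. Hence $D_N\le C2^me^{C\xi\sqrt\zeta N}\Cr_N$. Let $\zeta\to0$.
\end{proof}

\subsection{From crossings to separating sets}

Fix $p\in(0,1/2)$. In the rest of this section, \emph{no constant depends on $\xi$}. Define
\[
X_n(z)=\xi^{-1}\log\Ar_n(z)-h_{2^n}(z),\qquad Y_n(z)=\xi^{-1}\log\Ac_n(z)-h_{2^n}(z).
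\]
These variables depend on $h$ only modulo constants, and their laws do not depend on $z\in\BB Z^2$. Let $y_n$ be the least $y$ with $\BB P[Y_n(0)\le y]\ge p$.

\begin{lem}\label{lem-rsw}
There are $p'>0$ and $j_0$, depending only on $p$, with the following property. For each $j\ge j_0$ there are $K$ and $n_0$, depending only on $p$ and $j$, such that
\[
\BB P[X_{n-j}(0)\le y_n+K]\ge p'\qquad\text{for all }n\ge n_0 .
\]
\end{lem}

\begin{proof}
Let $R=2^n$, $r=2^{n-j}$ and $\zeta=e^{-13\pi}/9$. Normalize $h$ so that $h_R(0)=0$. The set $V=\zeta R\,\BB Z^2\cap B_{3R}(0)$ has a universal number of points.

Let $P$ be a path across $A_n(0)$, and let $x$ be a leftmost point of $P$. Choose $v\in V$ with $\re(x-v)\ge\zeta R$ and $|x-v|\le3\zeta R$. Since $P$ has diameter at least $R$,
\begin{equation}\label{eqn-shape}
\begin{gathered}
P\subset\{z:\re(z-v)\ge\zeta R,\ |z-v|\le5R\},\\
\text{and $P$ meets both $\{|z-v|\le3\zeta R\}$ and $\{|z-v|\ge R/3\}$.}
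\end{gathered}
\end{equation}
So there is a deterministic $v\in V$ such that, with probability at least $p/|V|$, some path satisfying~\eqref{eqn-shape} has cost at most $e^{\xi y_n}$.

Under $z\mapsto\log((z-v)/R)$, the image of such a path contains a lengthwise crossing of the rectangle $[\log3\zeta,\log\frac13]\times[-\frac\pi2,\frac\pi2]$. This rectangle has aspect ratio $13$. Let $\mcl R$ be $[-1.3r,1.3r]\times[1.1r,1.3r]$ or one of its three rotations by right angles about $0$. Let $F$ be the logarithm above, followed by a similarity taking the first rectangle to $\mcl R$. On the domain $U=\{\re(z-v)>\zeta R/2,\ |z-v|<6R\}$, the map $F$ is injective, and $|F'|\le1/4$ as soon as $2^{-j}\le\zeta$.

Let $\wt h$ be a whole-plane GFF with $\wt h_{8r}(0)=0$. By conformal invariance of the zero-boundary GFF, we can couple it with $h$ so that $\wt h\circ F-h$ is harmonic on $U$. After scaling by $R$, this coupling ranges over a finite list which does not depend on $n$. So for large $n$, outside an event of probability $p/(2|V|)$, Lemma~\ref{lem-map} applies to all paths satisfying~\eqref{eqn-shape}, with $\Lambda$ and $\kappa$ depending only on $p$ and $j$. Hence, with probability at least $p/(2|V|)$, the rectangle $\mcl R$ has a lengthwise crossing with $\wt h$-cost at most $e^{\xi(y_n+K_1)}$, where $K_1=K_1(p,j)$.

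On $B_{4r}(0)$ the covariance of $\wt h$ is $\log(8r/|z-w|)\ge0$. Gaussian vectors with nonnegative covariances are positively associated~\cite{Pit82}. Association passes to increasing functions and to limits, so it holds for the variables $\underline{\wt h}(S)$ which we use. The four crossing events are decreasing in these variables. So they all occur with probability at least $(p/(2|V|))^4=:2p'$. The four crossings separate the boundary circles of $\BB A_{r,2r}(0)$. Finally, $\wt h_r(0)$ has a fixed Gaussian law, so we can absorb it and the factor $4$ into $K$.
\end{proof}

Next we use many scales at once. Normalize $h$ so that $h_{2^n}(0)=0$. For $\ell\in\BB N$ and $w\in\BB Z^2\cap A_n(0)$, define
\[
I_w(h)=\xi^{-1}\log\min\{\Ar_{n-j}(w):\ell/4\le j\le\ell/2\}.
\]

\begin{lem}\label{lem-bypass}
There is $c_0=c_0(p)>0$ with the following property. For each sufficiently large $\ell$ there are $K$ and $n_0$, depending only on $p$ and $\ell$, such that $\BB P[I_w(h)>y_n+K]\le2^{-c_0\ell}$ for all $n\ge n_0$ and all $w$.
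\end{lem}

\begin{proof}
Consider the multiples $j$ of $4$ in $[\ell/4,\ell/2]$. There are at least $\ell/20$ of them. The annuli $\BB A_{2^{n-j-1},2^{n-j+2}}(w)$ are disjoint. On them we can write $h=h^j+\frk h^j$, with independent zero-boundary fields $h^j$ and harmonic functions $\frk h^j$. For fixed $\ell$, the variables $h_{2^{n-j}}(w)$ and $\sup_{B_3(A_{n-j}(w))}|\frk h^j|$ are tight, uniformly in $w$ and large $n$.

By Lemma~\ref{lem-rsw}, there is therefore $K_1=K_1(p,\ell)$ such that, for each $j$, the quantity $\Ar_{n-j}(w)$ computed from $h^j$ is at most $e^{\xi(y_n+K_1)}$ with probability at least $p'/2$. These events are independent. So the probability in the lemma is at most $(1-p'/2)^{\ell/20}$, plus the probability that one of the suprema exceeds $K-K_1$. The latter can be made arbitrarily small.
\end{proof}

\subsection{Completing the proof of Proposition~\ref{prop-compare}}

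The next lemma is where we use Section~\ref{sec-upper}.

\begin{lem}\label{lem-loop}
Given $c_0>0$, there is $u>0$ such that the following holds with probability tending to $1$ as $\ell\to\infty$. Let $h_1(0)=0$ and $\ep=2^{-\ell}$. There is a set $\Gamma\subset\ep\BB Z^2\cap\BB A_{5/4,7/4}(0)$ such that:
\begin{enumerate}[(a)]
\item every path across $\BB A_{1,2}(0)$ comes within distance $\ep$ of $\Gamma$;
\item $h_\ep(w)\le u\ell$ for all $w\in\Gamma$;
\item $h_\ep(w)\le-21u\ell$ for all but at most $2^{c_0\ell/2}$ points $w\in\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b=c_0/44$. By the upper bound in Theorem~\ref{thm-main}, we can fix $\beta$ with $\beta Q(\beta)<b$. By (M3), with probability tending to $1$ there is a loop $P$ around $\BB A_{4/3,5/3}(0)$ with $\int_Pe^{\beta h_\ep^*}|dz|\le\ep^{1-\beta Q(\beta)-o(1)}$. Let $\Gamma$ consist of the points of $\ep\BB Z^2$ within distance $\ep$ of $P$. Then (a) holds.

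For $w\in\Gamma$, the loop has Euclidean length at least $\ep$ in $B_{2\ep}(w)$. On these balls $|h_\ep^*-h_\ep(w)|\le C\sqrt\ell$, by a Gaussian union bound. So with probability tending to $1$,
\[
\sum_{w\in\Gamma}e^{\beta h_\ep(w)}\le2^{b\ell}.
\]
This gives (b) and (c) with $u=b\log2/\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-compare}]
Take $c_0$ from Lemma~\ref{lem-bypass} and $u$ from Lemma~\ref{lem-loop}. Set $\xi_0=\max\{1,8/u\}$, and choose $\zeta\in(0,1)$ with $11\zeta+4\sqrt\zeta\le u/2$. Let $q\in(0,p]$ be an admissible failure probability in Lemma~\ref{lem-annuli} for the rate $A=6/\zeta$. Let $x_n$ be the least $x$ with $\BB P[X_n(0)\le x]\ge1-q$. Lemma~\ref{lem-map}, applied to scalings, gives
\begin{equation}\label{eqn-quantile}
x_{n-j}\le x_n+10j\qquad\text{for }2\le j<n .
\end{equation}
We will find $\ell,M,n_0$, depending only on $p$, such that for $\xi\ge\xi_0$ and $n\ge n_0$,
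\begin{equation}\label{eqn-recursion}
x_n\le x_{n-\ell}+2u\ell\qquad\text{and}\qquad x_n\le\max\{x_{n-\ell}-20u\ell,\ y_n+M\}.
\end{equation}

Let $R=2^n$, $\rho=2^{n-\ell}$ and $m=\lceil\zeta\ell\rceil$. Normalize $h$ so that $h_R(0)=0$. Below, ``likely'' means with probability at least $1-q/5$, once $\ell$ is large and then $n$ is large, in a way that depends only on $p$.

\medskip\noindent\emph{Step 1: a low loop.} By scaling, it is likely that there is a set $\Gamma\subset\rho\BB Z^2$ as in Lemma~\ref{lem-loop}. We choose it as a function of the finite Gaussian vector $\mathbf h=(h_\rho(w))_{w\in\rho\BB Z^2\cap A_n(0)}$, and let it be empty if there is none. We call the exceptional points in (c) \emph{defects}.

\medskip\noindent\emph{Step 2: small separating sets.} Let $\mcl Z=2^{-m}\rho\,\BB Z^2\cap A_n(0)$. It has at most $e^{3\ell}$ points. By Lemma~\ref{lem-annuli} and a union bound, it is likely that each $z\in\mcl Z$ has some $j\in[2,m]$ with $X_{n-\ell-j}(z)\le x_{n-\ell-j}$. It is also likely that
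\[
h_{2^{-j}\rho}(z)-h_\rho(w)\le4\sqrt\zeta\,\ell\qquad\text{for all $z\in\mcl Z$, $j\in[2,m]$ and $w\in\rho\BB Z^2\cap B_{2\rho}(z)$.}
\]
Indeed, these are at most $e^{4\ell}$ Gaussian variables, with variances at most $m+C$. Now use~\eqref{eqn-quantile} and the choice of $\zeta$. For $z\in\mcl Z\cap B_{2\rho}(w)$, the ball $B_{2^{-m}\rho}(z)$ is surrounded by a compact set $K_z\subset B_\rho(z)$ with
\begin{equation}\label{eqn-small}
\xi^{-1}\log\mathsf L_h(K_z)\le x_{n-\ell}+u\ell/2+h_\rho(w).
\end{equation}

\noindent\emph{Step 3: bypassing the defects.} Write $h=\frk h+h^\circ$, where $\frk h=\BB E[h\mid\mathbf h]$. The function $\frk h$ is continuous, and $h^\circ$ is independent of $\mathbf h$. Let $\|\frk h\|_\infty=\sup_{B_{3R}(0)}|\frk h|$. Its law does not depend on $n$. So we can choose $K'=K'(p,\ell)$ for which $\|\frk h\|_\infty\le K'$ is likely.

Since $|I_w(h)-I_w(h^\circ)|\le\|\frk h\|_\infty$, independence and Lemma~\ref{lem-bypass} give
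\[
\BB P[I_w(h^\circ)>y_n+K+K']\le2\,\BB P[I_w(h)>y_n+K]\le2\cdot2^{-c_0\ell}.
\]
There are at most $2^{c_0\ell/2}$ defects, and they are independent of $h^\circ$. So it is likely that every defect $w$ has $I_w(h^\circ)\le y_n+K+K'$. On these two events, $B_{2\rho}(w)$ is surrounded by a compact set $K'_w\subset B_{R/8}(w)$ with
\begin{equation}\label{eqn-defect}
\xi^{-1}\log\mathsf L_h(K_w')\le y_n+K+2K' .
\end{equation}

\noindent\emph{Step 4: the recursion.} The five likely events occur together with probability at least $1-q$. A path across $A_n(0)$ comes within distance $\rho$ of some $w\in\Gamma$. It therefore meets $K_z$ for some $z\in\mcl Z\cap B_{2\rho}(w)$. If $w$ is a defect, it also meets $K'_w$.

This gives two separating sets in $A_n(0)$. The first is the union of the sets $K_z$ attached to all $w\in\Gamma$. The second uses $K'_w$ instead when $w$ is a defect. Each is a union of at most $e^{4\ell}$ sets, and $4\ell/\xi\le u\ell/2$. By~\eqref{eqn-small} and~\eqref{eqn-defect}, they give the two inequalities in~\eqref{eqn-recursion}, with $M=K+2K'+u\ell$.

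\medskip\noindent\emph{Step 5: counting scales.} A separating set in $A_n(0)$ meets every top-bottom crossing of $[-R,R]\times[0,2R]$. By~\eqref{eqn-dual}, Proposition~\ref{prop-exponent} and the positivity of $Q$, we have $x_n\ge0$ for all large $n$.

Call $n$ bad if $x_n>y_n+M$. Along a residue class modulo $\ell$, the sequence $x_n$ eventually rises by at most $2u\ell$ per step, and falls by at least $20u\ell$ at each bad $n$. So the bad $n$ have upper density at most $1/11$. If $n$ is not bad, then $X_n(0)\le x_n\le y_n+M\le Y_n(0)+M$ with probability at least $1-q-p$. This gives~\eqref{eqn-compare}.
\end{proof}

\section{Entropy gives the lower bound}\label{sec-entropy}

\subsection{Outline of the proof}

Let $\mcl P$ be a collection of cells which attains $\Cr_N$, with ties broken by a fixed rule. Let $\mu$ be the probability measure which gives mass $e^{\xi\uh(S)}/\Cr_N$ to the center of each $S\in\mcl P$. Write $\Ent_N(\xi)$ for its Shannon entropy. Note that $0\le\Ent_N(\xi)\le CN$.

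\begin{prop}\label{prop-entropy}
There are universal $\xi_0\geq1$ and $c>0$ such that for every $\xi\ge\xi_0$,
\[
\liminf_{N\to\infty}N^{-1}\BB E[\Ent_N(\xi)]\ge c/\xi .
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-increment} and of the lower bound in Theorem~\ref{thm-main}]
The function $\Phi_N(\xi)=\xi^{-1}\log\Cr_N$ is the minimum of finitely many analytic functions $\xi^{-1}\log\sum_{S\in\mcl P}e^{\xi\uh(S)}$. Differentiating the minimizing one gives $\Phi_N'(\xi)=-\xi^{-2}\Ent_N(\xi)$ for a.e.\ $\xi$. Hence
\[
\frac{\Phi_N(\xi_1)-\Phi_N(\xi_2)}N=\int_{\xi_1}^{\xi_2}\frac{\Ent_N(\xi)}{N\xi^2}\,d\xi .
\]
This quantity is bounded. By Proposition~\ref{prop-exponent}, it converges in probability to $(Q(\xi_1)-Q(\xi_2))\log2$. Take expectations, and apply Fatou's lemma and Proposition~\ref{prop-entropy}. This proves Theorem~\ref{thm-increment}.

Letting $\xi_2\to\infty$ gives $Q(\xi)\ge c\xi^{-2}$ for $\xi\ge\xi_0$. For $1\le\xi\le\xi_0$ we use $Q(\xi)\ge Q(\xi_0)$.
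\end{proof}

To prove Proposition~\ref{prop-entropy}, we consider a ball which carries some of the mass of $\mu$. We raise the field on a surrounding annulus in steps of $1/\xi$. Within $O(\xi)$ steps, the annulus must take a share of the cost comparable to that of the ball. The total change in the field is $O(1)$, so it distorts probabilities by only a constant factor. Hence, in the original field, the mass is shared in this way with probability of order at least $1/\xi$.

\subsection{Splitting the mass at one scale}

Fix smooth functions $f_0,\chi_0:\BB C\to[0,1]$ with the following properties:
\begin{itemize}
\item $f_0=1$ on $B_{1/4}(0)$, and $f_0$ is supported in $B_{1/2}(0)$;
\item $\chi_0=1$ on $\BB A_{7/8,3}(0)$, and $\chi_0$ is supported in $\BB A_{3/4,4}(0)$.
\end{itemize}
For $7\le n\le N-3$, let $\mcl Z_n=2^{n-3}\BB Z^2\cap B_{2^n}(\Sigma_N)$. For $z\in\mcl Z_n$, set $f_{n,z}=f_0(2^{-n}(\cdot-z))$ and $\chi_{n,z}=\chi_0(2^{-n}(\cdot-z))$. Their Dirichlet norms do not depend on $n$ or $z$. Define
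\[
m_{n,z}=\min\{\mu(f_{n,z}),\mu(\chi_{n,z})\}.
\]
For $M\ge1$, define the events
\begin{align*}
G_{n,z}&=\big\{\Ar_n(z)\le e^{M\xi}\Ac_n(z),\ |(h,\chi_{n,z})_\nabla|\le M\big\},\\
G'_{n,z}&=G_{n,z}\cap\big\{|(h,f_{n,z})_\nabla|\le M\big\}.
\end{align*}

\begin{lem}\label{lem-split}
There is a constant $C_M$, depending only on $M$, such that whenever $2^n\ge M\xi$,
\[
\BB E\big[\mu(f_{n,z})\mathbf 1_{G'_{n,z}}\big]\le C_M\,\xi\,\BB E[m_{n,z}]+C_M\,\xi^22^{-n}.
\]
\end{lem}

\begin{proof}
We drop the indices $n,z$, and evaluate $f$ and $\chi$ on a cell at its center. For any function $U$ on cells, let $F(U)$ be the least value of $\sum_{S\in\mcl P}e^{U(S)}$ over collections $\mcl P$ covering a left-right crossing of $\Sigma_N$. Put
\[
\alpha(U)=\frac{F(U+f)}{F(U)}-1,\qquad\beta(U)=\min\Big\{\alpha(U),\ \frac{F(U+\chi)}{F(U)}-1\Big\}.
\]
Both take values in $[0,e-1]$, are unchanged by adding a constant to $U$, and are $C$-Lipschitz in the sup norm. Write $U_h=\xi\uh$, so that $F(U_h)=\Cr_N$. Testing with the collection which is optimal for $U_h$ gives
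\begin{equation}\label{eqn-test}
\beta(U_h)\le(e-1)\,m_{n,z},\qquad \frac{F(U_h-f)}{F(U_h)}\le\mu(e^{-f})\le1-\frac{\mu(f)}2 .
\end{equation}

\medskip\noindent\emph{Step 1: raising the field on the ball increases the cost.} By~\eqref{eqn-weyl} and~\eqref{eqn-test},
\[
\alpha(U_{h-f/\xi})\ge\alpha(U_h-f)-C2^{-n}\ge\mu(f)/2-C2^{-n}.
\]
The event $G$ is unchanged when a multiple of $f$ is added to $h$. On $G'$, the density in~\eqref{eqn-cm} for the shift $-f/\xi$ is bounded below by a constant depending only on $M$. Therefore
\begin{equation}\label{eqn-step1}
\BB E[\mu(f)\mathbf 1_{G'}]\le C_M\,\BB E[\alpha(U_h)\mathbf 1_G]+C2^{-n}.
\end{equation}

\noindent\emph{Step 2: raising the field on the annulus.} We claim that on $G$,
\begin{equation}\label{eqn-step2}
\alpha(U_h)\le4\sum_{0\le j\le M\xi+1}\beta(U_h+j\chi).
\end{equation}
Let $F_j=F(U_h+j\chi)$ and $\Delta=F(U_h+f)-F_0$. We may assume that $\Delta>0$.

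First, $\Delta\le\Ar_n(z)$. To see this, remove the cells with $f>0$ from the optimal collection, and add an optimal cover of a separating set in $A_n(z)$. A top-bottom crossing which meets a removed cell must cross $A_n(z)$. So the new collection still meets every top-bottom crossing. It therefore covers a left-right crossing, and $f$ vanishes on it.

Next, take a crossing and a cover which attain $F_j$. If $f$ vanishes on the cover, then $F_j\ge F(U_h+f)=F_0+\Delta$. Otherwise the crossing contains a path across $A_n(z)$, and $\chi=1$ on all cells meeting that path. In this case $F_j\ge F_0+(e^j-1)\Ac_n(z)$. On $G$, both cases give $F_j\ge F_0+\Delta$ when $j\ge M\xi+1$.

Let $J$ be the largest integer with $F_J\le F_0+\Delta/2$. We have shown that $0\le J\le M\xi+1$. For $0\le j\le J$ we have $F_j\le2F_0$ and
\[
F(U_h+j\chi+f)-F_j\ge F(U_h+f)-F_j\ge\Delta/2 .
\]
Since $F_{J+1}-F_0>\Delta/2$, it follows that
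\[
\sum_{j=0}^J\beta(U_h+j\chi)\ge\frac1{2F_0}\sum_{j=0}^J\min\{\Delta/2,\ F_{j+1}-F_j\}\ge\frac\Delta{4F_0}.
\]
This proves~\eqref{eqn-step2}.

\medskip\noindent\emph{Step 3: undoing the shift.} Let $0\le j\le M\xi+1$. By~\eqref{eqn-weyl}, $\beta(U_h+j\chi)\le\beta(U_{h+j\chi/\xi})+Cj2^{-n}$. Since $j/\xi\le M+1$, the density in~\eqref{eqn-cm} for the shift $j\chi/\xi$ is bounded below on $G$ by a constant depending only on $M$. So
\[
\BB E[\beta(U_h+j\chi)\mathbf 1_G]\le C_M\,\BB E[\beta(U_h)]+C_M\,\xi2^{-n}.
\]
Sum over $j$, and combine with~\eqref{eqn-test}, \eqref{eqn-step1} and~\eqref{eqn-step2}.
\end{proof}

\subsection{Completing the proof of the lower bound}

\begin{lem}\label{lem-entropy}
We have $\sum_{n=7}^{N-3}\sum_{z\in\mcl Z_n}m_{n,z}\le C\Ent_N(\xi)$.
\end{lem}

\begin{proof}
This holds for any finitely supported probability measure $\mu$. Translate the dyadic grids by a common uniform vector in $[0,2^{N+5}]^2$. Let $H_k$ be the entropy of $\mu$ with respect to the squares of side $2^k$. Call the squares of side $2^{n+5}$ large and those of side $2^{n-3}$ small.

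The entropy of a probability vector is at least one minus its largest entry. By the chain rule, $H_{n-3}-H_{n+5}$ is therefore at least the sum, over large squares, of the mass outside the heaviest small square that they contain.

No small square meets the supports of both $f_{n,z}$ and $\chi_{n,z}$. So if a large square contains $B_{2^{n+2}}(z)$, its term in the sum is at least $m_{n,z}$. Such a large square exists with probability at least $1/2$. Each large square contains a bounded number of points of $\mcl Z_n$. Hence $\sum_zm_{n,z}$ is at most $C$ times the mean of $H_{n-3}-H_{n+5}$. Summing over $n$, these differences add up to at most $8\Ent_N(\xi)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-entropy}]
Choose $p\in(0,1/3)$ so that Lemma~\ref{lem-annuli}, with $A=20$, applies to events of probability at least $1-3p$. Take $M$ and $\xi_0$ from Proposition~\ref{prop-compare}. Increase $M$ so that the two bounds on Dirichlet inner products in $G'_{n,z}$ hold together with probability at least $1-p$. All these constants are universal.

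Fix $\xi\ge\xi_0$. Let $\mcl J$ be the set of integers $n\in[3N/4,N-3]$ which satisfy~\eqref{eqn-compare}. For large $N$ we have $|\mcl J|\ge N/8$. Also $\BB P[G'_{n,z}]\ge1-3p$ for $n\in\mcl J$ and $z\in\mcl Z_n$.

Let $v$ be the center of a cell meeting $\Sigma_N$, and let $z_n(v)$ be a nearest point of $\mcl Z_n$. Then $f_{n,z_n(v)}(v)=1$. The event $G'_{n,z_n(v)}$ is determined by the field in $\BB A_{2^{n-4},2^{n+4}}(v)$ modulo constants. Apply Lemma~\ref{lem-annuli} and a union bound over the $O(4^N)$ centers. With probability tending to $1$, for every $v$ this event occurs for at least $N/16$ values of $n\in\mcl J$. Since $\mu$ is a probability measure on these centers,
\[
\sum_{n\in\mcl J}\sum_{z\in\mcl Z_n}\BB E\big[\mu(f_{n,z})\mathbf 1_{G'_{n,z}}\big]\ge(1-o(1))\frac N{16}.
\]
By Lemmas~\ref{lem-split} and~\ref{lem-entropy}, the left side is at most
\[
C\xi\,\BB E[\Ent_N(\xi)]+C\xi^2\sum_{n\ge3N/4}4^{N-n}2^{-n}.
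\]
The last term is $O(\xi^22^{-N/4})$. Dividing by $N$ and letting $N\to\infty$ proves the proposition.
\end{proof}

\end{document}
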